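\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathbb I}
\newcommand{\eps}{\varepsilon}
\newcommand{\n}{\mathbf n}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Complete dilute expansion of the permeability]{A complete dilute expansion for the permeability of a randomly perforated domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Stokes flow through a random array of fixed balls with small volume fraction $\phi$, such as a Poisson or a hard-sphere array. We prove that the drag, that is, the normalized inverse permeability, has an asymptotic expansion to all orders in $\phi^{1/2}$ and $\log\phi$. For every $j$ we compute the coefficient of $(\phi\log\phi)^j$. It is a rational number which does not depend on the array, and it is at least $(j-1)!$. Hence the expansion, whose first terms were predicted by Brinkman and Childress, diverges.
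\end{abstract}

\section{Introduction}

Let $\omega$ be a stationary simple point process in $\R^3$ with intensity $\lambda>0$. A fixed unit ball is centered at each of its points. We set
$$
\mathcal O_S=\bigcup_{x\in S}B(x,1)\quad\text{for }S\subset\R^3,\qquad \phi=\frac{4\pi}{3}\lambda ,
$$
so that $\phi$ is the volume fraction of the balls when they do not overlap. A constant force $b\in\R^3$ drives a flow through this array:
\begin{equation}\label{stokes}
\left\{
\begin{array}{rcll}
-\Delta u+\nabla p&=&b,&\text{on }\R^3\setminus\overline{\mathcal O_\omega},\\
\div u&=&0,&\text{on }\R^3,\\
u&=&0,&\text{on }\mathcal O_\omega .
\end{array}
\right.
\end{equation}
Let $\mathcal V$ be the space of stationary fields $v(\omega,\cdot)\in H^1_{loc}(\R^3)$ which are divergence-free, vanish on $\mathcal O_\omega$ and satisfy $\E|\nabla v|^2<\infty$. By the solution to \eqref{stokes} we mean the field $u_b\in\mathcal V$ such that
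\begin{equation}\label{weak}
\E[\nabla u_b:\nabla w]=b\cdot\E w\qquad\text{for all }w\in\mathcal V .
\end{equation}
This is the cell problem associated with Darcy's law in a random medium \cite{BK,RT}. It defines the permeability matrix $K$ and the normalized drag $F$:
$$
Kb=\E u_b,\qquad F=(6\pi\lambda K)^{-1}.
$$
If every ball obeyed Stokes' law, $F$ would be the identity matrix $\I$. Our purpose is to describe $F$ to arbitrary precision as $\phi\to0$.

\medskip

The mathematical theory of dilute perforated domains justifies the approximation $F\approx\I$. For $N$ balls of radius $1/N$, the limit is the Stokes-Brinkman system with the friction given by Stokes' law \cite{Allaire,DGR,GH}. Mecherbet and Hillairet \cite{MH} estimated the error in $L^p$ for well-separated balls. For independent balls, H\"ofer and Jansen \cite{HJ} obtained nearly optimal rates and Gaussian fluctuations. Giunti \cite{Giunti} treated larger Poisson-distributed holes of vanishing volume fraction and derived Darcy's law, again with Stokes' coefficient.

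Brinkman, however, introduced his equation \cite{Brinkman} in order to compute the deviation from Stokes' law. His calculation, continued by Childress \cite{Childress}, Howells \cite{Howells} and Hinch \cite{Hinch}, gives formally
\begin{equation}\label{formal}
F=\Big(1+\frac3{\sqrt2}\,\phi^{1/2}+\frac{135}{64}\,\phi\log\phi\Big)\I+O(\phi).
\end{equation}
The square root comes from screening. The wake of one ball is damped by the others at the distance $\phi^{-1/2}$, and a region of that size contains about $\phi^{-1/2}$ balls. An expansion in the number of interacting balls therefore produces divergent integrals. This separates the problem from the effective viscosity and the settling speed of a suspension, whose first corrections involve finitely many particles and are justified in \cite{GVH,DG1,DG2}. Periodic arrays also behave differently, with corrections in powers of $\phi^{1/3}$ \cite{Hasimoto}. Formula \eqref{formal} raises three questions: does it continue to all orders, what is the form of the general term, and does the series converge? We answer them here.

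\medskip

We consider a family of processes indexed by $\lambda\in\,]0,\lambda_0]$. We denote by $\rho_n$ their correlation functions and by $h_n$ the truncated ones. Thus $h_1=\lambda$, and $\rho_n$ is the sum, over the partitions of its variables, of the products of the $h$'s of the blocks. For a translation-invariant function we write $\|h\|_*=\int|h(0,x_2,\dots,x_n)|\,{\rm d}x_2\cdots{\rm d}x_n$. Our assumptions are the following:
\begin{itemize}
\item the points do not accumulate:
\begin{equation}\label{H1}\tag{H1}
\rho_n\le(C_0\lambda)^n\quad\text{with $C_0$ independent of $n$ and $\lambda$};
\end{equation}
\item the correlations have a virial expansion: for all $M\ge n\ge2$,
\begin{equation}\label{H2}\tag{H2}
\Big\|h_n-\sum_{n\le k<M}\lambda^kh_{n,k}\Big\|_*\le C_{n,M}\lambda^M,
\end{equation}
where $h_{n,k}$ is translation-invariant and independent of $\lambda$, and $h_{n,k}(0,\cdot)$ is integrable with compact support.
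\end{itemize}
They hold for the Poisson process and for the equilibrium hard-sphere gas, and more generally for dilute Gibbs processes with a repulsive pair potential of finite range (Appendix \ref{app}).

\begin{thm}\label{thm1}
Assume \eqref{H1}-\eqref{H2}. Then $K$ is invertible for small $\phi$. There exist polynomials $P_k$ with matrix coefficients and $\deg P_k\le k/2$ such that, for every integer $N\geq1$,
\begin{equation}\label{expansion}
F=\sum_{k=0}^{N-1}\phi^{k/2}P_k(\log\phi)+O\big(\phi^{N/2}|\log\phi|^{\lfloor N/2\rfloor}\big)\qquad\text{as }\phi\to0 .
\end{equation}
The first two are $P_0=\I$ and $P_1=\frac3{\sqrt2}\I$.
\end{thm}

The second result requires a definition. A \emph{scheme of order $j$} is a sequence $\pi_0,\dots,\pi_j$ of partitions of $\{0,1,\dots,3j\}$ with three properties:
\begin{itemize}
\item $\pi_0$ has a single block;
\item $\pi_t$ is obtained from $\pi_{t-1}$ by splitting one block in two;
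\item each splitting separates exactly three pairs of consecutive integers.
\end{itemize}
We denote by $t(i)\in\{1,\dots,j\}$ the step at which $i-1$ and $i$ are separated. Let $\n_1,\dots,\n_j$ be independent and uniformly distributed on the unit sphere, and set
\begin{equation}\label{alpha}
\alpha_j=\frac1{j!}\Big(\frac{81}{128}\Big)^j\sum_{\text{schemes of order }j}\ \frac13\,\E\tr\prod_{i=1}^{3j}\big(\I+\n_{t(i)}\otimes\n_{t(i)}\big),
\end{equation}
where the product is ordered by increasing $i$.

\begin{thm}\label{thm2}
Assume \eqref{H1}-\eqref{H2}. For every $j\ge1$, the coefficient of $(\phi\log\phi)^j$ in \eqref{expansion} is $\alpha_j\I$. The numbers $\alpha_j$ are rational, and
$$
\alpha_1=\frac{135}{64},\qquad \alpha_2=\frac{357939}{10240},\qquad \alpha_j\ge(j-1)! .
$$
The series $\sum_k\phi^{k/2}P_k(\log\phi)$ diverges for almost every $\phi>0$.
\end{thm}

The two theorems contain \eqref{formal} as the case $N=3$. The second one shows that the bound on $\deg P_k$ is attained for every even $k$. No separation between the balls is assumed. We know of no earlier derivation, even a formal one, of \eqref{alpha} for $j\ge2$. We do not evaluate the remaining coefficients: the proof gives them only as limits.

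\medskip

The proof never uses asymptotics for the Stokes flow around several balls. We split the Stokes kernel into a part of range $\ell$ and a smooth part, with $\ell$ of order $\phi^{-1/4}$. The first part can be inverted exactly on each cluster of balls. This turns \eqref{stokes} into a Brinkman system without holes, in which the friction is random. Its Born series gains a power of $\ell$ at each step, and each term is a graph integral that we can expand in $\phi$ \emph{at fixed $\ell$}. The coefficients depend on $\ell$ in a way that we do not control. But $F$ does not depend on $\ell$, and this alone forces them to converge.

Several ingredients are borrowed. Expanding around the Brinkman medium is the idea of \cite{Childress,Howells,Hinch}. Splitting a positive kernel into positive short-range and long-range parts is classical in renormalization \cite{BGM} and is used in simulations of suspensions \cite{FBDS}. Our induction on graphs follows the pattern of Epstein and Glaser \cite{EG}, and its one-dimensional step is a case of the singular asymptotics lemma of \cite{BS}. The comparison of different values of $\ell$ is Campanato's argument \cite{Campanato}.

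\medskip

Section \ref{sec2} contains the reduction to a Brinkman system and the analysis of graph integrals. The theorems are proved in Section \ref{sec3}, and Section \ref{sec4} gathers some comments.

\medskip

We end with notations. For a stationary field, $\E v$ is the expectation of its mean on a unit cube, and $\|v\|_q=(\E|v|^q)^{1/q}$. A convolution operator and its kernel carry the same name, and $\hat f(\xi)=\int f(x)\exp(-ix\cdot\xi)\,{\rm d}x$. The inverse screening length is
$$
\kappa=\sqrt{6\pi\lambda}=\frac3{\sqrt2}\,\phi^{1/2}.
$$
The length $\ell$ is large, and whenever the point process is involved we require
\begin{equation}\label{range}
\tfrac14\le\kappa\ell^2\le1,\qquad\text{so that}\qquad \kappa\ell\le\ell^{-1},\quad\lambda\ell^3\le\ell^{-1},\quad\lambda^{-1}\lesssim\ell^4 .
\end{equation}
The constants in $\lesssim$ and $O(\cdot)$ may depend on the data in \eqref{H1}-\eqref{H2} and on the orders of the expansions and moments considered. They never depend on $\lambda$, on $\ell$, or on the regularization parameter $\mu$ introduced below.

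\section{Preliminary results on the Stokes and Brinkman operators}\label{sec2}

\subsection{The Stokes problem in the perforated space}

Large empty regions occur with positive probability, so we use a Poincar\'e inequality with an exponent below $2$, as in \cite{Giunti}.

\begin{lemma}\label{poincare}
Every $v\in\mathcal V$ satisfies $\|v\|_{4/3}\lesssim\lambda^{-1/2}\|\nabla v\|_2$. Consequently \eqref{weak} has a unique solution, $K$ is symmetric, and $\|u_b\|_{4/3}\lesssim\lambda^{-1}|b|$.
\end{lemma}

\begin{proof}
By \eqref{H2} we have $\|h_n\|_*\lesssim\lambda^n$. Each cumulant of the number of points in a ball of radius $r$ is therefore $O(\lambda r^3)$. When $\lambda r^3\ge1$, the sixth central moment is $O((\lambda r^3)^3)$, and the ball is empty with probability $O((\lambda r^3)^{-3})$.

Let $R\ge2$ be the smallest dyadic number such that $B(0,R/2)$ meets $\omega$, and let $\bar v$ be the mean of $v$ on $B(0,R)$. The Sobolev inequality gives
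$$
\|v-\bar v\|_{L^6(B(0,R))}\lesssim\|\nabla v\|_{L^2(B(0,R))}.
$$
Since $v$ vanishes on a unit ball contained in $B(0,R)$, the right-hand side also controls $|\bar v|$, hence $\|v\|_{L^6(B(0,1))}$. H\"older's inequality yields
$$
\|v\|_{4/3}^{4/3}\lesssim\sum_{r\text{ dyadic}}\mathbb P(R=r)^{1/3}\big(r^3\|\nabla v\|_2^2\big)^{2/3}\lesssim\lambda^{-2/3}\|\nabla v\|_2^{4/3}.
$$
Thus $\mathcal V$ is a Hilbert space on which $v\mapsto\E v$ has norm $O(\lambda^{-1/2})$. The other statements follow from the Riesz theorem.
\end{proof}

\subsection{Reduction to a Brinkman system with random friction}

Fix a radial probability density $\chi\in C_c^\infty(B(0,1/8))$ with $\hat\chi\ge0$, and set $\sigma=2\chi-\chi*\chi$. Let $\Sigma$ be the convolution with $\sigma_\ell=\ell^{-3}\sigma(\cdot/\ell)$. Its symbol is
$$
s(\xi)=1-(1-\hat\chi(\ell\xi))^2\in[0,1],
$$
and $1-s^4$ is comparable to $\min(1,\ell|\xi|)^4$. Let $G_0$ be the Stokes kernel. The symbol of $(1-\Sigma^4)G_0$ is
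$$
\big(|\xi|^2\I-\xi\otimes\xi\big)\Big(\frac{1-\hat\chi(\ell\xi)}{|\xi|^2}\Big)^2(1+s+s^2+s^3).
$$
By Newton's theorem, the fraction is the Fourier transform of a function supported in $B(0,\ell/8)$. Hence \emph{the kernel $(1-\Sigma^4)G_0$ is supported in $B(0,\ell)$}.

Let $\mathcal H\subset H^1(\R^3)$ be the Hilbert space of divergence-free fields with finite norm
$$
\|z\|_{\mathcal H}^2=\int\frac{|\xi|^2}{1-s^4}\,|\hat z|^2\frac{{\rm d}\xi}{(2\pi)^3}.
$$
The weight lies between $|\xi|^2$ and $|\xi|^2+C\ell^{-4}|\xi|^{-2}$. For $z=\curl\Psi$ with $\Psi\in H^2(\R^3)$, this gives
\begin{equation}\label{Hnorm}
\|z\|_{\mathcal H}^2\le\|\nabla z\|_{L^2}^2+C\ell^{-4}\|\Psi\|_{L^2}^2 .
\end{equation}
A divergence-free $v\in H^1_{loc}$ has an $H^2$ vector potential on any ball. Cutting off this potential, we see that $v$ coincides on any given bounded set with a compactly supported element of $\mathcal H$.

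For a finite set $S$, let $Z_Sv$ be the element of $\mathcal H$ of least norm which equals $v$ on $\mathcal O_S$. It is orthogonal to the fields vanishing on $\mathcal O_S$. We set
$$
t_S(v,w)=(Z_Sv,Z_Sw)_{\mathcal H}.
$$
In this formula, $Z_Sw$ may be replaced by any element of $\mathcal H$ equal to $w$ on $\mathcal O_S$. These objects depend on $\ell$ but not on $\lambda$. They are measurable in $S$, as one sees by penalizing the constraint.

\begin{lemma}\label{local}
Let $v,w\in H^1_{loc}$ be divergence-free.
\begin{enumerate}
\item[i)] The field $Z_Sv$ is supported within distance $\ell$ of $\mathcal O_S$ and has zero integral.
\item[ii)] There holds $\int\nabla Z_Sv:\nabla w=t_S(v,w-\Sigma^4w)$.
\item[iii)] If $\operatorname{dist}(S_1,S_2)>3\ell$, then $t_{S_1\cup S_2}=t_{S_1}+t_{S_2}$.
\item[iv)] On constant fields, $t_{\{x\}}$ is given by a matrix $\tau_\ell=6\pi\I+O(\ell^{-1})$.
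\end{enumerate}
\end{lemma}

\begin{proof}
Let $g\in C_c^\infty$ be supported at a distance larger than $\ell$ from $\mathcal O_S$. Then $(1-\Sigma^4)G_0g\in\mathcal H$ vanishes on $\mathcal O_S$. Its scalar product with $Z_Sv$, which equals $\int Z_Sv\cdot g$, is therefore zero. A divergence-free field with compact support has zero integral, so i) holds.

For ii), we may modify $w$ far from $S$ so that $w\in\mathcal H$. Both sides then equal $(Z_Sv,(1-\Sigma^4)w)_{\mathcal H}$.

In iii), $Z_{S_1}v$ vanishes on $\mathcal O_{S_2}$ and $Z_{S_2}v$ vanishes on $\mathcal O_{S_1}$. Hence $Z_{S_1\cup S_2}=Z_{S_1}+Z_{S_2}$, and the two ranges are orthogonal.

For iv), take $x=0$ and a unit vector $U$. Among divergence-free fields equal to $U$ on $B(0,1)$ and vanishing at infinity, the Dirichlet energy has the minimum $6\pi$. So $U\cdot\tau_\ell U\ge6\pi$. The minimizer is $\curl\Psi$, where
$$
\Psi(y)=\tfrac12\,U\times y\quad(|y|\le1),\qquad\Psi(y)=\Big(\frac3{4|y|}-\frac1{4|y|^3}\Big)U\times y\quad(|y|\ge1).
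$$
Cutting off $\Psi$ at the scale $\ell$ and using \eqref{Hnorm}, we get $U\cdot\tau_\ell U\le6\pi+C/\ell$.
\end{proof}

To represent $t_S$ by a kernel, we must apply it to fields which are not divergence-free. Fix $\zeta\in C_c^\infty(B(0,2))$ equal to $1$ on $B(0,1)$. Split $S$ into subsets $S'$ according to the connected components of $\bigcup_{x\in S}B(x,2)$, and let $x'$ be the barycenter of $S'$. For $v\in C^2$ we put
$$
E_Sv=\sum_{S'}\curl\Big[\Big(1-\prod_{x\in S'}(1-\zeta(\cdot-x))\Big)\Psi_{S'}\Big],\qquad
\Psi_{S'}(y)=\int_0^1r\,v(x'+r(y-x'))\times(y-x')\,{\rm d}r .
$$
The field $E_Sv$ depends only on the values of $v$ within distance $4|S|$ of $S$. By \eqref{Hnorm}, $\|E_Sv\|_{\mathcal H}\le C|S|^C\|v\|_{C^2}$. If $\div v=0$, then $\curl\Psi_{S'}=v$, so that $E_Sv=v$ on $\mathcal O_S$. We define a matrix kernel $a_S$ by
$$
U\cdot a_S(y,y')U'=t_S\big(E_S[\sigma_\ell(\cdot-y)U],\,E_S[\sigma_\ell(\cdot-y')U']\big),\qquad U,U'\in\R^3 .
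$$
It vanishes unless $y$ and $y'$ are within distance $4|S|+\ell$ of $S$. It is additive in the sense of Lemma \ref{local} iii). For divergence-free $\psi,\psi'$ we have
\begin{equation}\label{kernel}
|a_S|\le C|S|^C\ell^{-6},\qquad\iint\psi(y)\cdot a_S(y,y')\psi'(y')\,{\rm d}y\,{\rm d}y'=t_S(\Sigma\psi,\Sigma\psi').
\end{equation}

We link two points when their distance is at most $3\ell$, and we call \emph{clusters} the connected components of $\omega$. By \eqref{H1} and Cayley's formula, the expected number of connected $k$-point subsets of $\omega$ which meet a ball of radius $R$ is at most
\begin{equation}\label{cayley}
\frac{k^{k-2}}{(k-1)!}(C_0\lambda)^k|B(0,R)|\,|B(0,3\ell)|^{k-1}\le(R/\ell)^3(C/\ell)^k .
\end{equation}
So all clusters are almost surely finite. Let $A$ be the random operator with kernel $\sum_{S}a_S$, the sum running over the clusters.

We also need a version of $A$ which is polynomial in $\omega$. The kernel $a_S^c=\sum_{S'\subset S}(-1)^{|S\setminus S'|}a_{S'}$ vanishes unless $S$ is connected, by additivity. Let $A_n$ be the operator with kernel
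$$
\sum_{S\subset\omega,\ |S|\le n}a^c_S .
$$
A cluster with $k\le n$ points contributes equally to $A$ and $A_n$. For any $k$, both contributions are $O(k^{C}\ell^{-6})$, with $C$ depending on $n$, and they are supported within distance $Ck\ell$ of any point of the cluster. The ball $B(0,Ck\ell)$ meets $O(k^3)$ clusters, since these are $3\ell$-separated. By \eqref{cayley}, it meets one with $k$ points with probability at most $(C/\ell)^k$. Summing over $k$ with H\"older's inequality, we obtain for stationary $\psi$ and $1\leq q<\infty$:
\begin{equation}\label{Abound}
\|A_n\psi\|_q\lesssim\|\psi\|_{2q},\qquad\|(A-A_n)\psi\|_q\lesssim\ell^{-n/(2q)}\|\psi\|_{2q}.
\end{equation}

The next proposition replaces the holes, without any error, by the friction $\Sigma A\Sigma$.

\begin{prop}\label{reduction}
Let $\psi$ be stationary and divergence-free, and assume that $\psi$ and $\nabla\psi$ have finite moments of all orders. Then
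\begin{equation}\label{defu}
u=\Sigma^2\psi-\sum_{S\text{ \rm cluster}}Z_S\Sigma^2\psi
\end{equation}
belongs to $\mathcal V$, has mean $\E\psi$, and satisfies
$$
\E[\nabla u:\nabla w]=\E\big[\nabla\psi:\nabla\Sigma^2w+(\Sigma A\Sigma\psi)\cdot\Sigma^2w\big]\qquad\text{for all }w\in\mathcal V .
$$
\end{prop}

\begin{proof}
By Lemma \ref{local} i), the terms of the sum have disjoint supports and zero integral, and $u$ vanishes on $\mathcal O_\omega$. The bound on $E_S$ and \eqref{cayley} show that $u$ and $\nabla u$ have finite second moments. As $w=0$ on $\mathcal O_S$, Lemma \ref{local} ii) and \eqref{kernel} give
$$
-\int\nabla Z_S\Sigma^2\psi:\nabla w=t_S(\Sigma^2\psi,\Sigma^4w)=\int(\Sigma a_S\Sigma\psi)\cdot\Sigma^2w .
$$
By stationarity, the expectation of a sum over clusters is the mean, per unit volume, of the sum of the integrals of its terms. The required integrability follows from \eqref{cayley} and Lemma \ref{poincare}. This gives both $\E u=\E\psi$ and the identity.
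\end{proof}

\subsection{The Brinkman kernel and its graph integrals}

The Brinkman kernel decays like $|x|^{-3}$ and is not integrable. For $0\le\mu\le\kappa/2$, we regularize it by
$$
\hat G_{\kappa,\mu}(\xi)=\frac{|\xi|^2\I-\xi\otimes\xi}{(|\xi|^2+\kappa^2)(|\xi|^2+\mu^2)},\qquad
G_{\kappa,\mu}(x)=\frac1{4\pi(\kappa^2-\mu^2)}\int_\mu^\kappa(\nabla\otimes\nabla-\I\Delta)\,{\rm e}^{-r|x|}\,{\rm d}r .
$$
The second formula shows that
\begin{equation}\label{Gdecay}
|\nabla^jG_{\kappa,\mu}(x)|\lesssim|x|^{-1-j}(1+\kappa|x|)^{-2}{\rm e}^{-\mu|x|/4}.
\end{equation}
For $\mu>0$, the kernel $G=G_{\kappa,\mu}$ and its gradient are integrable, and $\int G=0$. Let $Y$ be the probability density with $\hat Y=\mu^2/(|\xi|^2+\mu^2)$. Comparing symbols, we find
\begin{equation}\label{Geq}
(-\Delta+\kappa^2)Gf+\nabla p=f-Yf,\qquad\div Gf=0,\qquad p=-\mu^{-2}\div Yf .
\end{equation}
For $\mu=0$ we write $G_\kappa$. With $\n=x/|x|$,
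$$
G_\kappa(x)=\frac1{4\pi|x|}\int_0^1r\,{\rm e}^{-r\kappa|x|}\big[\I+\n\otimes\n-r\kappa|x|(\I-\n\otimes\n)\big]{\rm d}r .
$$
This is smooth in $(\kappa,x)\in[0,\infty[\,\times(\R^3\setminus\{0\})$, and $|\partial_\kappa^jG_\kappa|\lesssim|x|^{j-1}$. Moreover,
\begin{equation}\label{Gtaylor}
G_\kappa(rx)=r^{-1}G_{r\kappa}(x),\qquad G_0(x)=\frac{\I+\n\otimes\n}{8\pi|x|},\qquad\partial_\kappa G_\kappa|_{\kappa=0}=-\frac{\I}{6\pi}.
\end{equation}

\medskip

Let $\Gamma$ be a connected oriented graph with $V$ vertices and $E$ edges. Loops and multiple edges are allowed. A \emph{bridge} is an edge whose removal disconnects $\Gamma$. Let $X=(\R^3)^V/\R^3$ be the space of positions of the vertices modulo translations, with the Lebesgue measure obtained by fixing one vertex. For $x\in X$, let $x_e$ be the difference between the endpoints of the edge $e$.

For any spanning tree $\mathcal T$ and any integrable functions $f_e$, there holds
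\begin{equation}\label{treebound}
\Big|\int_X\prod_ef_e(x_e)\,{\rm d}x\Big|\le\prod_{e\in\mathcal T}\|\hat f_e\|_{L^\infty}\prod_{e\notin\mathcal T}\|\hat f_e\|_{L^1},
\end{equation}
provided that the right-hand side is finite. To see this, apply Fourier inversion to the edges outside $\mathcal T$ and integrate in the coordinates $(x_e)_{e\in\mathcal T}$. The bound is unchanged if the $f_e$ are translated.

We now attach to each edge a signed measure $\nu_e$ of mass $1$ supported in $B(0,R)$. We assume that $\nu_e$ is either a function bounded by $R$ or a Dirac mass, and that the edges of the second kind form a forest. Let $\nu_e^\eps$ be the image of $\nu_e$ under $y\mapsto\eps y$. We set
$$
\mathcal G_{\kappa,\eps}(x)=\bigotimes_e(G_\kappa*\nu_e^\eps)(x_e),\qquad D=3(V-1)-E,\qquad L=\log(1/\eps).
$$
For $\eps>0$, the forest condition makes $\mathcal G_{\kappa,\eps}$ and its $\kappa$-derivatives locally integrable. Also,
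\begin{equation}\label{scaling}
\mathcal G_{\kappa,\eps}(rx)=r^{-E}\mathcal G_{r\kappa,\eps/r}(x).
\end{equation}
We define a tensor $c(\Gamma)$ by induction. If $V=1$, then $c(\Gamma)=\mathcal G_{0,1}$, which is $1$ if there is no loop. If $V\ge2$, then
\begin{equation}\label{recursion}
c(\Gamma)=\frac1{V-1}\sum_{\{\Gamma_1,\Gamma_2\}}c(\Gamma_1)\otimes c(\Gamma_2)\otimes\int_{\mathbb S^2}G_0(\n)^{\otimes3}\,{\rm d}\n .
\end{equation}
The sum runs over the partitions of the vertices into two connected induced subgraphs joined by exactly three edges. The last factor carries the indices of these three edges.

\begin{prop}\label{graph}
Assume that $\Gamma$ has no bridge. There are tensors $c_{a,b}$, indexed by integers, such that for every $M\geq 0$ and $0<\eps\le1$,
$$
\eps^{-D}\int_X\mathcal G_{1,\eps}=\sum_{a\le M}\sum_bc_{a,b}\,\eps^aL^b+O(\eps^M).
$$
The pairs which occur satisfy
\begin{equation}\label{index}
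0\le b\le V-1,\qquad a\ge-2(V-1-b).
\end{equation}
The last inequality is strict unless $(a,b)=(0,V-1)$, and $c_{0,V-1}=c(\Gamma)$. The bounds on the coefficients and on the remainder depend on the $\nu_e$ only through $R$.
\end{prop}

\begin{proof}
We first prove a local statement, for every connected $\Gamma$ and with $\kappa\geq0$ as a free parameter.

\smallskip

\emph{Claim.} There are distributions $T_{a,b}(\kappa)$ on $X$, smooth in $\kappa$ and indexed by \eqref{index}, such that for every $M\geq0$ and $0<\eps\le1$,
\begin{equation}\label{claim}
\eps^{-D}\int_X\mathcal G_{\kappa,\eps}\,\theta=\sum_{a\le M}\sum_b\langle T_{a,b}(\kappa),\theta\rangle\,\eps^aL^b+O(\eps^M).
\end{equation}
This may be differentiated in $\kappa$. It is uniform for $\kappa$ bounded, for $\theta$ in a bounded subset of $C_c^\infty(X)$, and in the $\nu_e$. Moreover, $T_{a,V-1}(0)$ is a combination of derivatives of order exactly $a$ of $\delta_0$, and $T_{0,V-1}(\kappa)=c(\Gamma)\delta_0$.

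\smallskip

Expansions of this kind are stable under tensor products, because a tensor product of bounded families of distributions is bounded. By Taylor's formula, they are also stable under multiplication by a smooth function of $(x,\kappa,\eps)$.

We argue by induction on $V$. If $V=1$, then $X$ is a point and $\eps^{-D}\mathcal G_{\kappa,\eps}=\mathcal G_{\kappa\eps,1}$ is a smooth function of $\kappa\eps$. The claim follows. Let now $V\ge2$.

\smallskip

\emph{Step 1: away from the origin.} Fix $x^0\in X\setminus\{0\}$. Delete the edges with $x_e^0\ne0$, and let $m$ be their number. What remains has connected components $\Gamma_1,\dots,\Gamma_q$, with $q\ge2$ and $m\ge q-1$. The deleted edges give factors which are smooth in $(x,\kappa,\eps)$ for $x$ near $x^0$ and $\eps$ near $0$. With obvious notations,
$$
X\simeq X_1\times\dots\times X_q\times\R^{3(q-1)},\qquad D=\sum_iD_i+3(q-1)-m .
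$$
The induction hypothesis therefore gives \eqref{claim} for $\theta$ supported near $x^0$. (For $\eps$ bounded below, local integrability is enough.) The exponents are
\begin{equation}\label{exponents}
a=m-3(q-1)+a_0+\sum_{i=1}^qa_i,\qquad b=\sum_{i=1}^qb_i ,
\end{equation}
where $(a_i,b_i)$ comes from $\Gamma_i$, and $a_0\ge0$ is the number of $\eps$-derivatives falling on the smooth factors. Applying \eqref{index} to each $\Gamma_i$, we find
\begin{equation}\label{away}
b\le V-q\le V-2,\qquad a\ge(m-q+1)-2(V-1-b).
\end{equation}
If $\Gamma$ has no bridge, then $m\ge q$ and the last inequality in \eqref{index} is strict. A partition of unity gives \eqref{claim} on $X\setminus\{0\}$.

\smallskip

\emph{Step 2: near the origin.} Let $\varphi_0\in C_c^\infty(X)$ equal $1$ near $0$, and let $\varphi=-x\cdot\nabla\varphi_0$. It remains to treat $\theta$ supported in $\{\varphi_0=1\}$. We have $\varphi_0(x)=\varphi_0(x/\eps)+\int_\eps^1\varphi(x/r)\,{\rm d}r/r$. By \eqref{scaling},
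\begin{equation}\label{scales}
\eps^{-D}\int_X\mathcal G_{\kappa,\eps}\,\theta=\int_X\mathcal G_{\kappa\eps,1}(x)\varphi_0(x)\theta(\eps x)\,{\rm d}x+\int_\eps^1J\Big(r,\frac\eps r\Big)\frac{{\rm d}r}r,
\end{equation}
where
$$
J(r,\delta)=\delta^{-D}\int_X\mathcal G_{\kappa r,\delta}(x)\varphi(x)\theta(rx)\,{\rm d}x .
$$
The first term in \eqref{scales} is smooth in $\eps\in[0,1]$. Since $\varphi$ vanishes near $0$, Step 1 gives
$$
J(r,\delta)=\sum_{a\le M+1}\sum_bJ_{a,b}(r)\,\delta^a\log^b(1/\delta)+\tilde J(r,\delta).
$$
The $J_{a,b}$ are smooth on $[0,1]$, and $\tilde J$ and its $r$-derivatives are $O(\delta^{M+1})$. We expand the $J_{a,b}$ to order $M+1$ and $\tilde J$ to order $M$ at $r=0$. We then put $\delta=\eps/r$ and integrate. Four kinds of terms appear.
\begin{itemize}
\item A monomial $r^i\delta^a\log^b(1/\delta)$ gives $\eps^i\int_\eps^1\delta^{a-i-1}\log^b(1/\delta)\,{\rm d}\delta$. If $i=a$, this is $\eps^aL^{b+1}/(b+1)$. Otherwise it is a combination of $\eps^i$ and of the $\eps^aL^{b'}$ with $b'\le b$.
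\item For a term $\delta^a\log^b(1/\delta)f(r)$ with $f=O(r^{M+2})$, we extend the integral to $0<r<1$ at the cost $O(\eps^{M+2})$. We get a combination of the $\eps^aL^{b'}$ with $b'\le b$.
\item For a term $r^ig(\delta)$ with $i\le M$ and $g=O(\delta^{M+1})$, we extend the integral to $0<\delta<1$ at the cost $O(\eps^{M+1})$. We get a multiple of $\eps^i$.
\item What is left is $O(r^{M+1}\delta^{M+1})$ and gives $O(\eps^{M+1}L)$.
\end{itemize}
The same computation applies to the $\kappa$-derivatives. This proves \eqref{claim}.

If $(a,b)$ ranges over the pairs of Step 1, the new pairs are $(a,b')$ with $b'\le b$, then $(i,0)$ with $i\ge0$, and $(a,b+1)$ with $a\ge0$. They all satisfy \eqref{index}. If there is no bridge, equality can occur only at $(0,V-1)$. Finally, the power $L^{V-1}$ arises only from $i=a\geq0$ and $b=V-2$:
$$
\langle T_{a,V-1}(\kappa),\theta\rangle=\frac{J_{a,V-2}^{(a)}(0)}{(V-1)\,a!},\qquad J_{a,V-2}(r)=\big\langle T_{a,V-2}(\kappa r),\varphi\,\theta(r\,\cdot)\big\rangle .
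$$
For $\kappa=0$, this involves only the derivatives of order $a$ of $\theta$ at $0$. For $a=0$, it reads
\begin{equation}\label{top}
T_{0,V-1}(\kappa)=\frac{\langle T_{0,V-2}(0),\varphi\rangle}{V-1}\,\delta_0 .
\end{equation}

\smallskip

\emph{Step 3: the top coefficient.} By \eqref{away}, a term with $b=V-2$ on $X\setminus\{0\}$ requires $q=2$ and $b_i=V_i-1$. By induction, it is supported in the subspace where $\Gamma_1$ and $\Gamma_2$ are each collapsed to a point. Near this subspace we use the following coordinates: the vector $y$ joining a chosen vertex of $\Gamma_1$ to a chosen vertex of $\Gamma_2$, and the positions in each $\Gamma_i$ relative to its chosen vertex.

The subspaces associated with different pairs $\{\Gamma_1,\Gamma_2\}$ meet only at $0$. So there is a smooth positive function on $X\setminus\{0\}$, homogeneous of degree one, which equals the corresponding $|y|$ in a conical neighborhood of each of them. The left-hand side of \eqref{top} does not depend on $\varphi_0$, and we take for $\varphi_0$ a function of this one. Near each subspace we then have $\varphi=\varphi(|y|)$, with $\int_0^\infty\varphi(r)\,{\rm d}r/r=1$.

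For $a=0$, \eqref{exponents} becomes $a_0+a_1+a_2=3-m$, with $a_0,a_1,a_2\ge0$. By induction, $T_{a_i,V_i-1}(0)$ takes exactly $a_i$ derivatives in the internal coordinates of $\Gamma_i$. Like the $\eps$-derivatives, they can fall only on the $m$ edges joining $\Gamma_1$ to $\Gamma_2$, where they produce spatial derivatives of $G_0$. Hence the contribution of $\{\Gamma_1,\Gamma_2\}$ is
$$
\int_{\R^3}\varphi(|y|)Q(y)\,{\rm d}y=\int_{\mathbb S^2}Q ,
$$
where $Q$ is a combination of products of $m$ entries of $G_0$ carrying $3-m$ derivatives in total. There is no such term if $m>3$. If $m=2$, then $Q$ is odd and the integral vanishes. If $m=1$, then $Q$ is a combination of derivatives of functions homogeneous of degree $-2$. The integral vanishes again, by the divergence theorem on an annulus. If $m=3$, we obtain the summand of \eqref{recursion}, because $G_0$ is even and each $\nu_e$ has mass $1$. The claim is proved.

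\smallskip

\emph{Step 4: large distances.} Assume that $V\geq2$ and that $\Gamma$ has no bridge. Given $x$, take a spanning tree of minimal total length. Its longest edge is not a bridge, so some edge outside the tree is at least as long. Therefore
\begin{equation}\label{summable}
\prod_e(1+|x_e|)^{-3}\le\sum_{\mathcal T}\prod_{e\in\mathcal T}(1+|x_e|)^{-3-3/(V-1)},
\end{equation}
and the right-hand side is integrable on $X$.

Take $\kappa=1$ and a partition of unity $\theta(\cdot-k)$ indexed by a lattice of $X$. Consider the cell $k$. By \eqref{Gdecay}, an edge for which $|k_e|$ exceeds a large constant gives a factor which is smooth in $x$ and in $\eps\in[0,1]$, with all derivatives $O(|k_e|^{-3})$. The other edges form subgraphs to which the claim applies on a fixed compact set. So the coefficients and the remainder in \eqref{claim} for this cell are $O(\prod_e(1+|k_e|)^{-3})$. By \eqref{summable} we can sum over $k$, and the proposition follows.
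\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec3}

In this section $n$ is a fixed large integer, $\kappa$ and $\ell$ satisfy \eqref{range}, and $G=G_{\kappa,\mu}$ with $0<\mu\le\kappa/2$. We compare the random friction with the constant $\kappa^2$:
$$
W=\Sigma A_n\Sigma-\kappa^2=\bar W+\Sigma\tilde A\Sigma,\qquad\bar W=\E W,\qquad\tilde A=A_n-\E A_n .
$$
The Born series of order $n$ defines a matrix $\mathcal R_\mu$:
$$
\mathcal R_\mu U=\kappa^2U+\sum_{m=1}^n(-1)^{m-1}\,\E\big[W(GW)^{m-1}U\big],\qquad U\in\R^3 .
$$
We first show that $\mathcal R_\mu$ approximates $K^{-1}$. We then expand it at fixed $\ell$.

\subsection{Extraction of the Born terms}

Let $\mathcal C_p(y_1,y_1',\dots,y_p,y_p')$ be the joint cumulant of the kernel values $A_n(y_1,y_1'),\dots,A_n(y_p,y'_p)$. It is a translation-invariant tensor.

\begin{lemma}\label{cumulants}
There are tensors $\mathcal C_{p,k}$, depending on $\ell$ but not on $\lambda$, such that for all $p,M\ge1$,
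$$
\Big\|\mathcal C_p-\sum_{1\le k<M}\lambda^k\mathcal C_{p,k}\Big\|_*\lesssim\lambda\ell^{1-M},\qquad\|\mathcal C_{p,k}\|_*\lesssim\ell^{3(k-1)},\qquad\mathcal C_{p,1}=\int_{\R^3}a_{\{x\}}^{\otimes p}\,{\rm d}x .
$$
On the support of $\mathcal C_{p,k}$, the mutual distances of the arguments are $O(\ell)$.
\end{lemma}

\begin{proof}
Expand the product of the $p$ sums defining $A_n$, and sort the terms according to which points coincide. Take the expectation and express the correlation functions in terms of the $h$'s. The moment becomes a finite sum over patterns. A pattern consists of the sizes of the $p$ sets, their coincidences, and a partition of the distinct points into blocks.

Call two of the $p$ factors adjacent if they share a point or meet a common block. The value of a pattern is the product of the values of its connected components. By the moment-cumulant formula, $\mathcal C_p$ is thus the sum over the connected patterns.

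Consider a connected pattern with $k$ distinct points. Each $a_S^c$ has $L^1$ norm $O(1)$ by \eqref{kernel}, and it vanishes unless $\operatorname{diam}S\le3n\ell$. Fix the relative positions inside each block, and the position of one block. By connectedness, the other blocks are confined to a set of measure $O(\ell^{3(k-1)})$. So the norm of the pattern is at most $C\ell^{3(k-1)}$ times the product of the norms $\|h\|_*$ of its blocks. We conclude by inserting \eqref{H2} and using $\lambda\ell^3\le\ell^{-1}$. Only the pattern with one point contributes at order $\lambda$.
\end{proof}

In particular $\|\mathcal C_p\|_*\lesssim\lambda$. The operator $\bar W$ is a convolution, and $\iint a_{\{x\}}=\tau_\ell=6\pi\I+O(\ell^{-1})$. By Lemma \ref{cumulants} with $M=2$, and since $\kappa\ell\le\ell^{-1}$, its symbol satisfies
\begin{equation}\label{Wbar}
|\widehat{\bar W}(\xi)|\lesssim\kappa^2\big(\ell^{-1}+\ell|\xi|\big)\lesssim\ell^{-1}(\kappa^2+|\xi|^2).
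\end{equation}
Hence, if $B$ is $G(\bar WG)^k\Sigma$ or $\Sigma G(\bar WG)^k\Sigma$, then
\begin{equation}\label{B}
\|\hat B\|_{L^\infty}\lesssim\kappa^{-2}\ell^{-k},\qquad\|\hat B\|_{L^1}\lesssim\ell^{-1-k}.
\end{equation}

We apply the moment-cumulant formula to each term of $\mathcal R_\mu$:
\begin{equation}\label{diagrams}
\mathcal R_\mu=\kappa^2\I+\sum_{m=1}^n(-1)^{m-1}\sum_\pi\mathcal D_\pi .
\end{equation}
Here $\pi$ runs over the partitions of the $m$ factors $W$. In $\mathcal D_\pi$, a singleton is replaced by $\bar W$, and the kernels $\tilde A$ in a block of size $p\ge2$ are replaced by $\mathcal C_p$. All integrals converge absolutely since $\mu>0$.

Let $\Gamma_\pi$ be the connected graph whose vertices are the blocks and whose edges are the $m-1$ factors $G$. If $\Gamma_\pi$ has a bridge, we integrate over the translations of one side of it. As $\int G=0$, we find $\mathcal D_\pi=0$.

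Assume that $m\ge2$ and that there is no bridge. The first and last factors are then not singletons. Let $V'$ be the number of blocks which are not singletons, and let $m'$ be their total size. We absorb the singletons into the edges. This leaves $V'$ vertices and $m'-1$ edges of the form $B$. We fix the relative positions of the arguments of each cumulant, apply \eqref{treebound} and \eqref{B}, and then integrate the cumulants:
\begin{equation}\label{Dbound}
|\mathcal D_\pi|\lesssim\lambda^{V'}\kappa^{-2(V'-1)}\ell^{-(m'-V')}\ell^{-(m-m')}\lesssim\lambda\,\ell^{-(m-V')}.
\end{equation}
Together with \eqref{Wbar} for $m=1$, this gives $|\mathcal R_\mu|\lesssim\lambda$.

\begin{prop}\label{born}
If $n>32$ and $\ell$ is large, then $K$ is invertible and
$$
\limsup_{\mu\to0}|K^{-1}-\mathcal R_\mu|\lesssim\lambda\,\ell^{4-n/8}.
$$
\end{prop}

\begin{proof}
Fix a unit vector $U$ and set $\psi_j=(-GW)^jU$. We claim that, for every even $q$,
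\begin{equation}\label{psi}
\|\psi_j\|_q\lesssim\ell^{-j/2}.
\end{equation}
Since $G$ annihilates constants, $\psi_j$ is, for $j\ge1$, a sum of chains $\pm B_1\tilde AB_2\tilde A\cdots B_i\tilde AU$, with the $B$'s as in \eqref{B}. Consider a product of $q$ chains evaluated at the origin. Suppose that it contains $m$ factors $\tilde A$, hence $qj-m$ factors $\bar W$.

Its expectation is a sum over the partitions of the $\tilde A$'s into $V\le m/2$ blocks, because $\tilde A$ is centered. With one more vertex for the origin, the $m$ factors $B$ form a connected graph whose spanning trees have $V$ edges. By \eqref{treebound} and \eqref{B}, each term is bounded by
$$
C\lambda^V\kappa^{-2V}\ell^{-(m-V)}\ell^{-(qj-m)}\lesssim\ell^{-qj/2}.
$$
This proves \eqref{psi}.

\smallskip

Set $\psi=\sum_{j\le n}\psi_j$ and $f=\sum_{j<n}W\psi_j$. Then $\psi=U-Gf$, so that $\E\psi=U$. Also $\mathcal R_\mu U=\kappa^2U+\E f$. By \eqref{Geq},
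\begin{equation}\label{residual}
-\Delta\psi+\Sigma A\Sigma\psi+\nabla p=\mathcal R_\mu U+g,\qquad g=W\psi_n+\Sigma(A-A_n)\Sigma\psi+(Yf-\E f).
\end{equation}
The fields $\psi$, $\nabla\psi$ and $p$ are stationary and have finite moments of all orders. By \eqref{Abound} and \eqref{psi}, the first two terms of $g$ are $O(\ell^{-n/8})$ in the norm $\|\cdot\|_4$.

The last term is bounded in $\|\cdot\|_8$ uniformly in $\mu$. We check that it tends to $0$ in $\|\cdot\|_2$. Up to a constant, $Yf$ is a sum of chains whose first factor is $B_1=Y(\bar WG)^k\Sigma$. For this factor,
$$
\|\hat B_1\|_{L^\infty}\lesssim1,\qquad\|\hat B_1\|_{L^1}\lesssim\int\frac{\mu^2s(\xi)}{|\xi|^2}\,{\rm d}\xi\lesssim\mu^2 .
$$
In the variance of $Yf$, only the partitions with a block meeting both chains remain. The two edges at the origin then lie on a cycle, and we can choose a spanning tree which avoids one of them. By \eqref{treebound}, the variance tends to $0$ with $\mu$. Interpolation gives $\limsup_{\mu\to0}\|g\|_4\lesssim\ell^{-n/8}$.

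\smallskip

Let $u$ be given by \eqref{defu}. We test \eqref{residual} against $\Sigma^2w$ and apply Proposition \ref{reduction}:
\begin{equation}\label{approx}
\E[\nabla u:\nabla w]=\mathcal R_\mu U\cdot\E w+\E[g\cdot\Sigma^2w]\qquad\text{for all }w\in\mathcal V .
\end{equation}
For $w=u_b$, the left-hand side is $b\cdot U$ by \eqref{weak}. Lemma \ref{poincare} then yields $|U-K\mathcal R_\mu U|\lesssim\lambda^{-1}\|g\|_4$. So $K\mathcal R_\mu=\I+O(\ell^{4-n/8})$ for small $\mu$. The result follows from $|\mathcal R_\mu|\lesssim\lambda$.
\end{proof}

\subsection{Two steps common to both proofs}

Let $\mathcal P_d$ be the space of combinations, with matrix coefficients, of the functions $\kappa^k\log^j\kappa$ with $0\le2j\le k\le d$. It is finite-dimensional and invariant under dilations of $\kappa$. We now regard $F$ as a function of $\kappa$.

\begin{prop}\label{fixedl}
For every $N>0$ there is $d$ such that, for every large $\ell$, some $p_\ell\in\mathcal P_d$ satisfies
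$$
|F(\kappa)-p_\ell(\kappa)|\lesssim\kappa^N\qquad\text{for all }\kappa\in[\tfrac14\ell^{-2},\ell^{-2}].
$$
\end{prop}

\begin{proof}
Take $n>16N+32$. By Proposition \ref{born}, it is enough to approximate $\mathcal D_\pi/\lambda$ for small $\mu$, when $\Gamma_\pi$ has no bridge. This time we keep the singletons as vertices, and $V$ denotes the total number of blocks.

We split each $\bar W$ into $\Sigma\mathcal C_1\Sigma$ and $-6\pi\lambda$, and we attach the operators $\Sigma$ to the adjacent edges. The two outermost ones act on constants and can be dropped. Once the relative positions of the arguments of each cumulant are fixed, there remains the graph integral
$$
\mathcal I=\int_X\bigotimes_e(G*\nu_e^\ell)(x_e)\,{\rm d}x,
$$
where each $\nu_e$ is a translate of $\sigma*\sigma$, $\sigma$ or $\delta_0$. A Dirac mass occurs only between two singletons. Such edges form disjoint paths, hence a forest.

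We apply \eqref{treebound} with a spanning tree containing this forest. It gives $|\mathcal I|\lesssim\kappa^{-2(V-1)}$, uniformly in $\mu$ and in the translations. We may therefore replace each cumulant by its expansion from Lemma \ref{cumulants}, with an error $O(\ell^{1-M})$ on $\mathcal D_\pi/\lambda$.

After this replacement the $\nu_e$ are supported in a fixed ball. We let $\mu\to0$ by dominated convergence, using \eqref{Gdecay} and \eqref{summable}. We are left with a finite sum of terms
\begin{equation}\label{terms}
\lambda^{k-1}\int\mathcal I\,{\rm d}\mathfrak m,\qquad k\ge V .
\end{equation}
Here $\mathfrak m$ is a tensor-valued measure on the relative positions. It does not depend on $\lambda$, and its total variation is $O(\ell^{3(k-V)})$. By \eqref{scaling},
$$
\mathcal I=\int_X\mathcal G_{\kappa,\ell}=\ell^D\,\eps^{-D}\int_X\mathcal G_{1,\eps},\qquad\eps=\kappa\ell\le\ell^{-1}.
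$$
We insert the expansion of Proposition \ref{graph}. The remainder in \eqref{terms} is $O(\ell^{D-M})$, with $D\le3n$. For $M$ large, all the errors are $O(\kappa^N)$. The other terms have the form
$$
C(\ell)\,\kappa^{2(k-1)+a}\log^b\frac1{\kappa\ell},
$$
and \eqref{index} gives
\begin{equation}\label{degree}
2(k-1)+a\ge2(k-V)+2b\ge2b .
\end{equation}
So they belong to $\mathcal P_d$ for some $d$ independent of $\ell$.
\end{proof}

The next lemma removes the dependence on $\ell$. It needs no a priori bound on the coefficients.

\begin{lemma}\label{campanato}
Let $N>0$ be a non-integer. Assume that, for all large $i$, some $q_i\in\mathcal P_d$ satisfies $|F-q_i|\le C2^{-iN}$ on $[2^{-i-2},2^{-i}]$. Then, for $k<N$, the coefficient of $\kappa^k\log^j\kappa$ in $q_i$ has a limit $\gamma_{k,j}$, and
$$
F(\kappa)=\sum_{0\le2j\le k<N}\gamma_{k,j}\,\kappa^k\log^j\kappa+O(\kappa^N|\log\kappa|^d).
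$$
\end{lemma}

\begin{proof}
Let $\gamma^i_{k,j}$ be the coefficients of $q_i$. The function $(q_{i+1}-q_i)(2^{-i}\,\cdot)$ belongs to $\mathcal P_d$ and is $O(2^{-iN})$ on $[1/4,1/2]$. All norms on $\mathcal P_d$ are equivalent, so its coefficients are $O(2^{-iN})$. Undoing the dilation, we get
$$
|\gamma^{i+1}_{k,j}-\gamma^i_{k,j}|\lesssim2^{-i(N-k)}\,i^{d/2}.
$$
For $k<N$ the sequence converges, and $|\gamma^i_{k,j}-\gamma_{k,j}|$ obeys the same bound. For $k>N$, summation shows that $|\gamma_{k,j}^i|$ obeys it as well. Multiplying by $\kappa^k|\log\kappa|^j$ for $\kappa\in[2^{-i-2},2^{-i}]$ gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

We apply Lemma \ref{campanato} to $q_i=p_\ell$ with $\ell^2=2^i$, for arbitrarily large non-integer $N$. An asymptotic expansion in the functions $\kappa^k\log^j\kappa$ is unique, so the $\gamma_{k,j}$ do not depend on $N$. The remainder after any order is then bounded by the terms of the next order. Since $\kappa=\frac3{\sqrt2}\phi^{1/2}$, this is \eqref{expansion}.

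\smallskip

It remains to identify $P_0$ and $P_1$. We first show that $|\mathcal D_\pi|\lesssim\lambda\ell^{-3}\log\ell$ whenever $\pi$ has several blocks. By \eqref{Dbound}, only three partitions without a bridge need attention. For $\{1,3\},\{2\}$, the first bound in \eqref{Wbar} gives
$$
|\mathcal D_\pi|\lesssim\lambda\int\frac{\kappa^2(\ell^{-1}+\ell|\xi|)}{(\kappa^2+|\xi|^2)^2}\,s(\xi)^2\,{\rm d}\xi\lesssim\lambda\big(\kappa\ell^{-1}+\kappa^2\ell\log\ell\big)\lesssim\lambda\ell^{-3}\log\ell .
$$
For $\{1,3\},\{2,4\}$ and $\{1,4\},\{2,3\}$, there are three edges, and at least two of them join the two vertices. Hence
$$
|\mathcal D_\pi|\lesssim\lambda^2\|\Sigma^2G\|_{L^\infty}\|\Sigma^2G\|_{L^2}^2\lesssim\lambda^2\ell^{-1}\kappa^{-1}\lesssim\lambda\ell^{-3}.
$$
Since $\ell^{-3}\log\ell\lesssim\kappa^{5/4}$, we may apply Lemma \ref{campanato} with $N=5/4$, keeping in $p_\ell$ only the term $\kappa^2\I$ of \eqref{diagrams} and the partitions with one block.

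For these, the coefficients of $\kappa^0$ and $\kappa^1$ involve only $\mathcal C_{m,1}$. By \eqref{Gtaylor}, each of the $m-1$ factors $\Sigma^2G_\kappa$ has value $O(\ell^{-1})$ and derivative $-\I/(6\pi)$ at $\kappa=0$. The two coefficients are therefore
$$
\frac{\tau_\ell}{6\pi}+O(\ell^{-1})\qquad\text{and}\qquad\frac{\tau_\ell^2}{(6\pi)^2}+O(\ell^{-1}),
$$
where the main terms come from $m=1$ and $m=2$ respectively. Both tend to $\I$. Thus $F=(1+\kappa)\I+o(\kappa)$, which completes the proof. \qed

\subsection{Proof of Theorem \ref{thm2}}

\emph{Identification of the coefficients.} Fix $j\ge1$ and a non-integer $N>2j$. Note that $n>3j+1$ in Proposition \ref{fixedl}. By Lemma \ref{campanato}, we must find the limit as $\ell\to\infty$ of the term $\kappa^{2j}\log^j\kappa$ in $p_\ell$.

A contribution to this term has $2(k-1)+a=2j$ and $b\ge j$. So both inequalities in \eqref{degree} are equalities. Proposition \ref{graph} then forces
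$$
k=V=j+1,\qquad a=0,\qquad b=j .
$$
The contribution of \eqref{terms} is thus $\lambda^j\log^j(1/\kappa)\,\ell^D\int c(\Gamma_\pi)\,{\rm d}\mathfrak m$. Here $\mathfrak m$ is built from first-order terms only, and it has bounded variation.

We iterate \eqref{recursion}. If $c(\Gamma_\pi)\ne0$, the vertices can be separated by $j$ successive splittings, each of which cuts three edges. So exactly $3j$ edges are not loops, and $-D$ is the number of loops. The graphs with a loop contribute $O(\ell^{-1})$. Moreover, every vertex has at least three edges, so $\pi$ has no singleton.

For a graph without loops, \eqref{recursion} gives
\begin{equation}\label{solved}
c(\Gamma_\pi)=\frac1{j!}\sum\ \bigotimes_{t=1}^j\int_{\mathbb S^2}G_0(\n_t)^{\otimes3}\,{\rm d}\n_t ,
\end{equation}
where the sum runs over the ordered sequences of such splittings. Indeed, if the first splitting leaves $j_1$ and $j_2$ splittings to be performed on its two sides, these can be interleaved in $(j-1)!/(j_1!\,j_2!)$ ways.

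Number the $m=3j+1$ factors $W$ from $0$ to $3j$. A partition $\pi$ together with a sequence of splittings is then a scheme of order $j$. Conversely, read any scheme backwards. Each step joins two connected subgraphs by three edges. So all the subgraphs are connected and $\Gamma_{\pi_j}$ has no bridge. Every scheme therefore occurs exactly once.

The tensor \eqref{solved} does not depend on the $\nu_e$. Integrating it against $\mathfrak m$ replaces each of the $3j+1$ kernels $a_{\{x\}}$ by its integral $\tau_\ell$, which tends to $6\pi\I$. We include the sign in \eqref{diagrams} and the factor $1/(6\pi)$ in $F$. The limiting term is
$$
(-1)^{3j}(4\pi\lambda)^j\log^j(1/\kappa)\,\frac1{j!}\sum_{\text{schemes}}\E\prod_{i=1}^{3j}6\pi G_0(\n_{t(i)}).
$$
Each expectation is a multiple of $\I$, by rotation invariance. We have
$$
6\pi G_0(\n)=\tfrac34(\I+\n\otimes\n),\qquad4\pi\lambda=3\phi,\qquad\log(1/\kappa)=-\tfrac12\log\phi+O(1).
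$$
Since $3\cdot\frac12\cdot(\frac34)^3=\frac{81}{128}$, the coefficient of $(\phi\log\phi)^j$ is $\alpha_j\I$.

\medskip

\emph{The weights.} Expand the product in \eqref{alpha}. Its trace is $3$ plus a sum of products of scalar products $\n_t\cdot\n_{t'}$. These are polynomials in the coordinates with nonnegative integer coefficients. Every monomial in the coordinates has a nonnegative rational expectation. Hence each scheme has a rational weight which is at least $1$.

\medskip

\emph{Counting the schemes.} Contracting the three pairs separated at the last step turns a scheme of order $j$ into one of order $j-1$. Conversely, given a scheme of order $j-1$, choose a block of $\pi_{j-1}$, with $r$ elements say. No two of them are consecutive. Replace them by $r$ runs of consecutive integers, of total length $r+3$, and color each run alternately in black and white. The two colors define the last splitting. Every scheme of order $j$ is obtained in this way exactly once, up to the exchange of colors.

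There is one scheme of order $1$, with blocks $\{0,2\}$ and $\{1,3\}$. Its weight is $\frac13(8+1+1)=\frac{10}3$, so that $\alpha_1=135/64$.

There are $16$ schemes of order $2$. Put $Q_t=\I+\n_t\otimes\n_t$. For each $i\in\{0,1,2,3\}$, four of them have the trace $\tr(Q_2^iQ_1^2Q_2^{3-i}Q_1)$. For $i=0,3$, the weight is $(10/3)^2$. For $i=1,2$, the trace equals $17+40(\n_1\cdot\n_2)^2+9(\n_1\cdot\n_2)^4$, and the weight is $\frac13(17+\frac{40}3+\frac95)=\frac{482}{45}$. Hence
$$
\alpha_2=\frac12\Big(\frac{81}{128}\Big)^2\cdot8\Big(\frac{100}9+\frac{482}{45}\Big)=\frac{357939}{10240}.
$$

For the lower bound, take a block with $r\ge2$ elements. Replace one element by a run colored black, white, black. Replace another one by a run of length two, colored in either order. Color the remaining elements in black. There are $2r(r-1)$ choices. They give distinct schemes, because the black block has $r+1$ elements and the white one has $2$.

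We start from either block of the scheme of order $1$, and we always continue with the black block. For $j\ge2$ this produces
$$
2\prod_{r=2}^j2r(r-1)=2^j\,j!\,(j-1)!
$$
schemes of order $j$. Therefore $\alpha_j\ge(81/64)^j(j-1)!\ge(j-1)!$.

\medskip

\emph{Divergence.} We use a theorem of P\'olya (see \cite{AZ}): if $P$ is a monic polynomial of degree $j$ and $y>0$, then $\{x\in\R:|P(x)|\le y^j\}$ has measure at most $4y$. Fix a unit vector $U$ and an integer $M\ge1$. Consider the set of $x\ge-M$ such that
$$
{\rm e}^{jx}\,|U\cdot P_{2j}(x)U|\le M\qquad\text{for all }j\ge1 .
$$
Its measure is at most $4{\rm e}^M(M/\alpha_j)^{1/j}$ for every $j$, hence zero. If the series converges at $\phi$, its terms are bounded, and $\log\phi$ belongs to one of these countably many null sets. \qed

\section{Final remarks}\label{sec4}

The proof also approximates the flow. Take $b=\mathcal R_\mu U$ and $w=u-u_b$ in \eqref{approx}. For small $\mu$, Lemma \ref{poincare} gives
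$$
\|\nabla(u-u_b)\|_2\lesssim\ell^{2-n/8},\qquad\|u-u_b\|_{4/3}\lesssim\ell^{4-n/8}.
$$
So the field \eqref{defu}, built from finitely many Born terms and from problems posed on single clusters, is accurate to any prescribed power of $\phi$.

\medskip

The coefficients $\alpha_j$ are universal because only the one-ball cumulants $\mathcal C_{p,1}$ enter their computation. A scheme describes $j+1$ balls placed at $j$ widely separated distances, all between the radius and the screening length, with three reflections at each distance. Short-range correlations and near-contacts can affect only lower powers of the logarithm. The divergence comes from the number of these multiple reflections.

\medskip

We have not addressed whether some summation procedure recovers $F$ from its divergent expansion. The two-dimensional problem, in which the natural small parameter is $1/|\log\phi|$, is not covered either.

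\appendix
\section{Poisson and Gibbs arrays}\label{app}

For the Poisson process, $\rho_n=\lambda^n$ and $h_n=0$ for $n\ge2$. So \eqref{H1}-\eqref{H2} hold.

Consider an even pair potential with values in $[0,\infty]$ which vanishes outside $B(0,R)$. Hard spheres correspond to the value $+\infty$ on $B(0,2)$, with $R=2$. We use the following classical facts, see \cite[Chapter 4]{Ruelle} and \cite{Penrose}. For small activity $z$, the infinite-volume Gibbs process is stationary, it satisfies $\rho_n\le z^n$, and for $n\ge1$,
$$
h_n(x_1,\dots,x_n)=\sum_{k\ge n}\frac{z^k}{(k-n)!}\int\Phi_k(x_1,\dots,x_k)\,{\rm d}x_{n+1}\cdots{\rm d}x_k .
$$
The Ursell functions $\Phi_k$ are translation-invariant and independent of $z$, and $\Phi_1=1$. Moreover, $|\Phi_k|$ is at most the number of trees on $x_1,\dots,x_k$ whose edges all have length at most $R$.

Thus the coefficient of $z^k$ in $h_n$ has compact support modulo translations. Its norm $\|\cdot\|_*$ is at most $k^{k-2}|B(0,R)|^{k-1}/(k-n)!$. So the series converges in this norm for ${\rm e}\,z\,|B(0,R)|<1$. In particular, $\lambda=h_1=z+O(z^2)$ is analytic in $z$ and can be inverted near $0$. Substituting $z=z(\lambda)$ gives \eqref{H2}. For small $\lambda$ we have $z\le2\lambda$, which gives \eqref{H1}.

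\end{document}
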